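\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem*{th*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{defi}{Definition}

\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\indic}{\mathbf 1}

\begin{document}

\title[Integrable and bounded orbit equivalence]{On integrable and bounded orbit equivalence of $\Z^d$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two free ergodic actions of $\Z^d$, $d\ge2$, which are integrably orbit equivalent are boundedly orbit equivalent. For $d=1$ this is a consequence of Belinskaya's theorem. The bounded orbit equivalence is obtained by correcting the given one inside each orbit. We also show that such a correction may be impossible if only one of the two cocycles is integrable, or if both have only a sublinear moment.
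\end{abstract}

\maketitle

\section{Introduction}

Given two free, ergodic, measure preserving actions $T$ and $S$ of $\Z^d$ on standard probability spaces $(X,\mu)$ and $(Y,\nu)$, an {\em orbit equivalence} is a measure preserving bijection $\theta:X\to Y$ which sends almost every $T$-orbit onto an $S$-orbit. It comes with two $\Z^d$-valued cocycles $\alpha$ and $\beta$, defined by
\begin{equation}\label{cocycles}
\theta(T^vx)=S^{\alpha(v,x)}\theta(x),\qquad \theta^{-1}(S^wy)=T^{\beta(w,y)}\theta^{-1}(y).
\end{equation}
Let $e_1,\dots,e_d$ be the canonical basis. We say that $\theta$ is {\em integrable} (resp. {\em bounded}) if all the functions $\alpha(e_i,\cdot)$ and $\beta(e_i,\cdot)$ belong to $L^1$ (resp. $L^\infty$). Thus a bounded orbit equivalence is a uniformly bi-Lipschitz bijection of $\Z^d$ on each orbit, whereas an integrable one may tear the orbits at all scales. Two orbit equivalences $\theta$, $\theta'$ from $T$ to $S$ are {\em cohomologous} if $\theta(x)$ and $\theta'(x)$ lie in the same orbit for a.e.\ $x$.

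When $d=1$, a theorem of Belinskaya \cite{bel} states that if $\alpha$ is integrable then $T$ is conjugate to $S$ or to $S^{-1}$. In particular integrable and bounded orbit equivalence are the same relation. When $d\ge2$ no conjugacy can be expected, since every free ergodic action is boundedly orbit equivalent to a mixing one \cite{ff}. There remains the question whether the two relations still agree. The closest result we know is due to Austin \cite{aus}: integrably orbit equivalent $\Z^d$-actions admit a bounded {\em stable} orbit equivalence, that is, one between subsets of positive measure (see also \cite{djr} for the related notion of Kakutani equivalence). To our knowledge the question was open for orbit equivalences between the whole spaces. We answer it positively (see Theorem~\ref{main} for a more precise statement).

\begin{th*}
Let $d\ge2$. Every integrable orbit equivalence between free ergodic actions of $\Z^d$ is cohomologous to a bounded one.
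\end{th*}

It follows that for these actions $L^p$ orbit equivalence does not depend on $p\in[1,\infty]$, that it is transitive, and that the $L^1$ full group of \cite{lm} is a complete invariant for it (see Corollary~\ref{full}).

It is not hard to replace $\alpha$ by a Lipschitz cocycle, but the new cocycle is no longer a bijection of $\Z^d$. It creates an excess of points in some regions and a deficit in others, and the amount to be transported from the former to the latter need not have finite mean. We show that bijectivity can be restored provided this transport can be carried out by a stationary flow whose average on large balls grows sublinearly (see Theorem~\ref{criterion}). This step is a nonlinear relative of the solenoidal Lipschitz truncation of \cite{bdf}. The flow is then built one scale at a time: a cluster of diameter $\rho$ which has to travel a distance $2^k$ is sent through a tube of volume $\rho^{d-1}2^k$, and the integrability of $\alpha$ and $\beta$ makes the total density of these tubes finite.

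Belinskaya's theorem needs no assumption on $\beta$. For $d\ge2$ we can dispense with such an assumption if $\alpha\in L^p$ for some $p>d$ (see Theorem~\ref{onesided}), but not if $\alpha$ is merely integrable. More precisely we have (see Section~\ref{examples})

\begin{th*}
Let $d\ge2$. There is an orbit equivalence for which $\alpha$ is integrable and which is not cohomologous to a bounded one. For every nondecreasing $\varphi:\R_+\to\R_+$ with $\varphi(t)=o(t)$, there is also an orbit equivalence for which all the $\varphi(|\alpha(e_i,\cdot)|)$ and $\varphi(|\beta(e_i,\cdot)|)$ are integrable and which is not cohomologous to a bounded one.
\end{th*}

These examples concern the correction of a given orbit equivalence; in both of them $S=T$. For $d=1$, the optimality of integrability is known in a stronger form \cite{cjlt}.

\section{Some properties of integrable cocycles}

From now on $d\ge2$. Except in Section~\ref{examples} we identify $Y$ with $X$ by means of $\theta$. We discard invariant null sets whenever convenient, so that $T$ and $S$ are free Borel actions with the same orbits and $T^vx=S^{\alpha(v,x)}x$. We always assume that the $\alpha(e_i,\cdot)$ are integrable, and we define the matrix $M$ by
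$$Me_i=\int_X\alpha(e_i,x)\,d\mu(x).$$
The letters $C$, $c$ denote positive constants which depend only on $d$ and $M$. We write $B(y,t)$ for Euclidean balls, $B_t=B(0,t)$, and $Q(v,\rho)=\{u\in\Z^d\mid\|u-v\|_\infty\le\rho\}$.

A Borel family $(u_x)_{x\in X}$ of functions, measures or subsets of $\R^d$ is {\em stationary} if $u_{T^vx}$ is the translate of $u_x$ by $-v$. For instance any Borel set $E\subset X$ gives the stationary set $E_x=\{v\in\Z^d\mid T^vx\in E\}$. We often omit the index $x$. The following facts will be used.

\begin{description}
\item[Ergodic theorems] If $g\in L^1(X)$, the averages of $g(T^vx)$ over large balls or cubes converge to $\int g$, almost everywhere and in $L^1$. If $g^*(x)$ is the supremum of the averages of $|g(T^vx)|$ over the cubes $Q(0,\rho)$, then $\mu(g^*>\lambda)\le C\|g\|_1/\lambda$.

\item[Mass transport] If $m\ge0$ is a Borel function of two points in the same orbit, then $\int\sum_{x'}m(x,x')\,d\mu(x)=\int\sum_{x'}m(x',x)\,d\mu(x)$.

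\item[Borel choices] A locally finite Borel graph has a Borel maximal independent set \cite{kst}. Choices inside finite subsets of $X$ are made with a fixed Borel linear order.

\item[Poincar\'e inequality] For a function $u$ on $\Z^d$ let $Du(v)=\sum_i|u(v+e_i)-u(v)|$. If $Q=Q(v,\rho)$ and $u_Q$ is the average of $u$ on $Q$, then
\begin{equation}\label{poincare}
\sum_Q|u-u_Q|\le C\rho\sum_QDu.
\end{equation}
Summing over dyadic radii gives the usual pointwise bound
\begin{equation}\label{pointwise}
|u(v)-u(v')|\le C|v-v'|\left((Du)^*(v)+(Du)^*(v')\right),
\end{equation}
where $(Du)^*(v)$ is the supremum of the averages of $Du$ over the cubes $Q(v,\rho)$.

\item[Segments] For $a,b\in\R^d$ we denote by $[a,b]$ the vector measure given by the length on the segment from $a$ to $b$ times its unit tangent. Then $\dv[a,b]=\delta_a-\delta_b$.
\end{description}

\begin{defi}
An {\em $\e$-map} is a Borel family of maps $F_x:\R^d\to\R^d$ of the form $F_x(y)=M(y+\psi_x(y))$, where $\psi_x$ is $\e$-Lipschitz, such that
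\begin{equation}\label{equivariant}
F_{T^vx}(y)=F_x(y+v)-\alpha(v,x)\qquad\text{for all $v\in\Z^d$.}
\end{equation}
\end{defi}

Note that $\alpha(\cdot,x)$ itself satisfies \eqref{equivariant} on $\Z^d$. The next statement is a standard Lipschitz truncation, close to what is done in \cite{djr,aus}.

\begin{pro}\label{trunc}
We have $|\det M|=1$, and $\e$-maps exist for every $\e>0$.
\end{pro}

\begin{proof}
Let $u(v,x)=\alpha(v,x)-Mv$. Let $h(x)$ and $u_n(v,x)$ be the averages of $u(w,x)$ and $u(v,T^wx)$, respectively, over $w\in Q(0,n)$. The cocycle identity gives
$$u_n(v,x)=u(v,x)+h(T^vx)-h(x),$$
and $\sum_i|u_n(e_i,\cdot)|$ tends to $0$ in $L^1$ as $n\to\infty$. Given $\eta>0$, we take $n$ large and use \eqref{pointwise} and the maximal inequality. We find a set $E$ with $\mu(E)>1-\eta$, on which $h$ is bounded, such that
\begin{equation}\label{good}
|u(v,x)+h(T^vx)-h(x)|\le\eta|v|\qquad\text{if $x\in E$ and $T^vx\in E$.}
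\end{equation}

For a.e.\ $x\in E$ and $t$ large, the set $E_x\cap B_t$ has at least $(1-\eta)|B_t|$ points, and $\alpha(\cdot,x)$ maps it injectively into $MB_t+B_{\eta t+O(1)}$. Letting $t\to\infty$ and then $\eta\to0$ we obtain $|\det M|\ge1$. Conversely, by the ergodic theorem for $S$, there are at least $(1-\eta)|B_t|$ points $w\in\Z^d\cap B_t$ such that $S^wx\in E$. Each of them is equal to $\alpha(v,x)$ for some $v\in E_x$, and for $\eta$ small \eqref{good} shows that $v\in M^{-1}B_{(1+C\eta)t+O(1)}$. Therefore $|\det M|\le1$.

Now choose $E'\subset E$ of positive measure on which $h$ oscillates by at most $\eta$. By \eqref{good}, the function $u(\cdot,x)$ is $2\eta$-Lipschitz on the nonempty set $E'_x$. We extend each of its coordinates to $\R^d$ by
$$\bar u^j_x(y)=\inf_{v\in E'_x}\left(u^j(v,x)+2\eta|y-v|\right).$$
Then $\bar u_{T^vx}(y)=\bar u_x(y+v)-u(v,x)$, so that $F_x(y)=My+\bar u_x(y)$ is a $C\eta$-map.
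\end{proof}

If $F$ is an $\e$-map with $\e\le1/2$, each $F_x$ is a $C$-bi-Lipschitz homeomorphism of $\R^d$. We let
\begin{equation}\label{lambda}
\Lambda_x=F_x^{-1}(\Z^d),\qquad P_x(v)=F_x^{-1}(\alpha(v,x)),\qquad b(x)=F_x^{-1}(0).
\end{equation}
The set $\Lambda_x$ is stationary and $c$-separated, and $P_x$ is a bijection from $\Z^d$ onto $\Lambda_x$. By \eqref{equivariant},
\begin{equation}\label{displacement}
P_x(v)=v+b(T^vx).
\end{equation}

\section{A sufficient condition for boundedness}

\begin{thm}\label{criterion}
There exists $\e_0>0$, depending only on $d$ and $M$, with the following property. Let $F$ be an $\e$-map with $0<\e\le\e_0$. Assume that there is a stationary, locally finite vector measure $V$ such that for a.e.\ $x$
\begin{equation}\label{hyp}
\dv V_x=\sum_{v\in\Z^d}\delta_v-\sum_{\lambda\in\Lambda_x}\delta_\lambda,\qquad\limsup_{t\to\infty}\frac{|V_x|(B_t)}{t^{d+1}}\le\e.
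\end{equation}
Then $\theta$ is cohomologous to a bounded orbit equivalence whose cocycle $\alpha'$ satisfies
\begin{equation}\label{conclusion}
|\alpha'(v,x)-Mv|\le C\e|v|+C\qquad\text{for all $v\in\Z^d$ and a.e.\ $x$.}
\end{equation}
\end{thm}

The proof consists of two lemmas. The first one corrects the Jacobian of $F$ by Moser's method \cite{mos}.

\begin{lem}\label{volume}
Under the assumptions of Theorem~\ref{criterion} there is a $C\e$-map $G$ such that each $G_x$ preserves Lebesgue measure.
\end{lem}

\begin{proof}
Choose $R\ge1/\e$ so large that the set $E$ of those $x$ for which $|V_x|(B_t)\le2\e t^{d+1}$ for all $t\ge R$ has positive measure. The function
$$s(y)=R+\dist(y,E_x)$$
is stationary and $1$-Lipschitz. Any ball $B(y,s(y))$ is contained in $B(v,2s(y))$ for some $v\in E_x$, hence
\begin{equation}\label{localV}
|V|\big(B(y,s(y))\big)\le C\e\,s(y)^{d+1}\qquad\text{for all $y\in\R^d$.}
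\end{equation}

We first smooth $F$ at the scale $s$. Let $\{y_i\}$ be a stationary subset of $\Z^d$ which is maximal for the condition $|y_i-y_j|\ge(s_i+s_j)/200$ for $i\ne j$, where $s_i=s(y_i)$. If $\e_0$ is small, the balls $B(y_i,s_i/50)$ cover $\R^d$. The balls $B(y_i,s_i/2)$ have overlap at most $C$. Let $B_i=B(y_i,s_i/25)$. Each $B_i$ meets at most $C$ balls $B_j$, and these are contained in $B(y_i,s_i/7)$. From a fixed bump function we get a stationary smooth partition of unity $\{\varphi_i\}$, with $\varphi_i$ supported in $B_i$ and $s_i|\nabla\varphi_i|+s_i^2|\nabla^2\varphi_i|\le C$. Let
$$\tilde\psi=\sum_i\psi(y_i)\varphi_i,\qquad\tilde F(y)=M(y+\tilde\psi(y)).$$
Since $\psi$ is $\e$-Lipschitz and $\sum\varphi_i=1$, we have
$$|\tilde\psi-\psi|\le C\e s,\qquad|\nabla\tilde\psi|\le C\e,\qquad|\nabla^2\tilde\psi|\le C\e/s,$$
and $\tilde F$ satisfies \eqref{equivariant}. Thus $\tilde F$ is a smooth $C\e$-map. Since $|\det M|=1$, the stationary function $J=|\det D\tilde F|$ satisfies
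\begin{equation}\label{jacobian}
|J-1|+s|\nabla J|\le C\e.
\end{equation}

Next we write $1-J$ as a divergence. With $I=[0,1)^d$, let
$$W=\sum_{v\in\Z^d}\int_{v+I}[y,v]\,dy\;+\;V\;+\;\sum_{w\in\Z^d}\int_{w+I}[F^{-1}(w),\tilde F^{-1}(z)]\,dz.$$
In the last sum, the segments starting at $\lambda=F^{-1}(w)$ have length at most
$$C|z-\tilde F(\lambda)|\le C\left(1+|F(\lambda)-\tilde F(\lambda)|\right)\le C\e s(\lambda)\le s(\lambda)/2.$$
They can meet $B(y,s(y))$ only if $|\lambda-y|\le3s(y)$, and there are at most $Cs(y)^d$ such points $\lambda$. The first sum gives this ball a mass at most $Cs(y)^d\le C\e s(y)^{d+1}$. Therefore $W$ is a stationary measure which satisfies \eqref{localV} as well, and by \eqref{hyp} we have $\dv W=1-J$.

We now replace $W$ by a Lipschitz vector field. Let
$$c_{ij}=\int(\varphi_i\nabla\varphi_j-\varphi_j\nabla\varphi_i)\cdot dW.$$
Then $c_{ij}=-c_{ji}$, $c_{ij}=0$ unless $B_i$ meets $B_j$, and
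$$|c_{ij}|\le C\e s_i^d,\qquad\sum_jc_{ij}=-\int\nabla\varphi_i\cdot dW=\int\varphi_i(1-J).$$
Let $\chi_i$ be a fixed bump function, translated and rescaled so that it is supported in $B_i$ and has integral one, and let
$$f_i=\varphi_i(1-J)-\frac12\sum_jc_{ij}(\chi_i+\chi_j).$$
The function $f_i$ is smooth, is supported in $B(y_i,s_i/7)$, has integral zero, and satisfies $|f_i|+s_i|\nabla f_i|\le C\e$. By antisymmetry, $\sum_if_i=1-J$.

Recall that Bogovskii's operator (see \cite[Section III.3]{gal}) associates linearly to each $f\in C_c^\infty(B_1)$ of integral zero a field in $C_c^\infty(B_1,\R^d)$ with divergence $f$. It is bounded from $W_0^{1,p}$ to $W_0^{2,p}$ for $1<p<\infty$, and thus from $C^1$ to $C^1$. After rescaling it gives fields $U_i$ supported in $B(y_i,s_i/2)$ with $\dv U_i=f_i$. Their sum $U$ is smooth and stationary, and
\begin{equation}\label{fieldU}
\dv U=1-J,\qquad|U|\le C\e s,\qquad|\nabla U|\le C\e.
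\end{equation}

Finally let $J_t=1-t+tJ$ for $0\le t\le1$. By \eqref{jacobian} and \eqref{fieldU}, the field $U/J_t$ is $C\e$-Lipschitz on $\R^d$. Its flow $\Phi_t$ is therefore globally defined and $|D\Phi_1-\mathrm{Id}|\le C\e$. Since $\partial_tJ_t+\dv U=0$, the quantity $J_t(\Phi_t)\det D\Phi_t$ does not depend on $t$, so that $G=\tilde F\circ\Phi_1$ preserves Lebesgue measure. The map $\Phi_1-\mathrm{id}$ is stationary, hence $G$ satisfies \eqref{equivariant} and is a $C\e$-map.
\end{proof}

To come back to $\Z^d$ we use a result of Marks and Unger. Consider the graph on $X$ which joins $x$ to $T^vx$ when $\|v\|_\infty=1$. A {\em discrete flow} is an antisymmetric real function $\phi$ on its edges, and its divergence at $x$ is $\sum_{x'}\phi(x,x')$. It is proved in \cite[Section 5]{mu} that, for a free Borel action of $\Z^d$ with $d\ge2$, {\em every Borel discrete flow with integer divergence differs by at most $3^d$ from an integer-valued Borel discrete flow with the same divergence.}

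The passage from a bounded flow to a bijection, by exchanging points between large cells, is the one used in \cite[Section 5]{gs} and, in the Borel setting, in \cite{mu}.

\begin{lem}\label{rounding}
Let $G$ be a $\frac12$-map such that each $G_x$ preserves Lebesgue measure. Then there is a Borel bijection $\theta':X\to X$ such that
$$\theta'(T^vx)=S^{w_x(v)}x,\qquad\text{with}\quad|w_x(v)-G_x(v)|\le C.$$
\end{lem}

\begin{proof}
Let $q(x)=T^{\lfloor G_x^{-1}(0)\rfloor}x$, the integer part being taken in each coordinate. By \eqref{equivariant} we have $q(S^wx)=T^{\lfloor G_x^{-1}(w)\rfloor}x$. The numbers
$$a(v,w)=|G_x(v+I)\cap(w+I)|$$
depend only on the pair $(T^vx,S^wx)$. Their sum over $v$, or over $w$, is equal to one, and they vanish unless $|v-G_x^{-1}(w)|\le C$. We send the mass $a(v,w)$ from $T^vx$ to $q(S^wx)$ along the shortest lattice path which changes the coordinates one after the other. This defines a Borel discrete flow, bounded by $C$, whose divergence at $x$ is $1-\sharp q^{-1}(x)$. By the result just quoted there is an integer-valued flow $\phi$ with the same properties.

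Choose a stationary maximal $n$-separated subset of $\Z^d$, and assign each point of an orbit to a nearest point of this subset. This divides the orbits into cells of diameter at most $2n$, each with at least $cn^d$ points. A cell contains all the lattice points in the interior of a convex Voronoi polytope of diameter at most $Cn$, and is contained in this polytope. Hence at most $Cn^{d-1}$ edges leave it. Let $\phi(Z,Z')$ be the total flow from a cell $Z$ to another cell $Z'$. We fix $n$, depending only on $d$ and $M$, so that
$$\sum_{Z'}|\phi(Z,Z')|\le Cn^{d-1}\le\sharp Z.$$
Whenever $\phi(Z,Z')>0$ we may thus allot $\phi(Z,Z')$ points of $Z$ to $Z'$, no point being used twice. The remaining points of $Z$ are allotted to $Z$ itself. The number of points allotted to $Z$ is
$$\sharp Z-\sum_{Z'}\phi(Z,Z')=\sharp q^{-1}(Z),$$
and we let $\theta'$ map them bijectively onto $q^{-1}(Z)$. The sets $q^{-1}(Z)$ form a partition of $X$, so $\theta'$ is a bijection. Moreover $x$ and $q(\theta'(x))$ lie in equal or adjacent cells. This gives $|G_x^{-1}(w_x(v))-v|\le C$, and the lemma follows.
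\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We apply Lemma~\ref{rounding} to the map given by Lemma~\ref{volume}. The bijection $\theta'$ preserves each orbit, hence it preserves $\mu$ and is an orbit equivalence cohomologous to $\theta$. Its cocycle is $\alpha'(v,x)=w_x(v)-w_x(0)$, which satisfies \eqref{conclusion}. If $\e_0$ is small, \eqref{conclusion} also shows that $|v|\le C$ whenever $|\alpha'(v,x)|=1$. Thus the inverse cocycle is bounded too.
\end{proof}

If $\alpha$ has enough moments, the points can simply be moved along straight lines.

\begin{thm}\label{onesided}
Assume that the $\alpha(e_i,\cdot)$ belong to $L^p$ for some $p>d$. Then $\theta$ is cohomologous to a bounded orbit equivalence.
\end{thm}

\begin{proof}
Under this assumption the ergodic theorem of Boivin and Derriennic \cite{bd} states that $\alpha(v,x)=Mv+o(|v|)$ as $|v|\to\infty$, for a.e.\ $x$. Let $F$ be an $\e$-map with $\e$ small. Then
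$$|P_x(v)-v|\le C|\alpha(v,x)-F_x(v)|\le C\e|v|+o(|v|).$$
For $t$ large, a segment $[v,P_x(v)]$ which meets $B_t$ therefore satisfies $|v|\le2t$ and has length at most $C\e t$. Thus $V_x=\sum_v[v,P_x(v)]$ satisfies \eqref{hyp} with $C\e$ in place of $\e$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{The integrable case}

\begin{thm}\label{main}
Assume that $\theta$ is integrable. Then for every $\e>0$ it is cohomologous to a bounded orbit equivalence whose cocycle satisfies
$$|\alpha'(v,x)-Mv|\le\e|v|+C\qquad\text{for all $v\in\Z^d$ and a.e.\ $x$,}$$
where $C$ depends only on $d$ and $M$.
\end{thm}

In view of Proposition~\ref{trunc} and Theorem~\ref{criterion}, it suffices to prove

\begin{pro}\label{flow}
Assume that $\theta$ is integrable and let $F$ be a $\frac12$-map. Then there is a stationary, locally finite vector measure $V$ such that for a.e.\ $x$
$$\dv V_x=\sum_{v\in\Z^d}\delta_v-\sum_{\lambda\in\Lambda_x}\delta_\lambda,\qquad|V_x|(B_t)=o(t^{d+1})\quad\text{as $t\to\infty$.}$$
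\end{pro}

We define the {\em perimeter} of a Borel set $A\subset X$ by
$$\per_T(A)=\sum_{i=1}^d\|\indic_A\circ T^{e_i}-\indic_A\|_1,$$
and $\per_S(A)$ in the same way. We begin by sorting the points according to the size of the displacement $b$ defined in \eqref{lambda}.

\begin{lem}\label{levels}
There is a Borel partition $X=\bigcup_{k\ge0}A_k$ such that $|b|\le2^{k+1}$ on $A_k$ and such that the numbers
$$a_k=\mu(A_k)+2^k\per_T(A_k)+2^k\per_S(A_k)$$
have a finite sum.
\end{lem}

\begin{proof}
From \eqref{displacement}, applied with $v=e_i$ and with $v=\beta(e_i,x)$, we have
$$b(T^{e_i}x)=F_x^{-1}(\alpha(e_i,x))-e_i,\qquad b(S^{e_i}x)=F_x^{-1}(e_i)-\beta(e_i,x).$$
Since $b(x)=F_x^{-1}(0)$ and $F_x^{-1}$ is Lipschitz, the function $g=|b|$ satisfies
$$|g(T^{e_i}x)-g(x)|\le1+C|\alpha(e_i,x)|,\qquad|g(S^{e_i}x)-g(x)|\le C+|\beta(e_i,x)|.$$
Let $p(t)=\per_T(\{g>t\})+\per_S(\{g>t\})$. By Fubini's theorem,
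$$\int_0^\infty p(t)\,dt=\sum_i\left(\|g\circ T^{e_i}-g\|_1+\|g\circ S^{e_i}-g\|_1\right)<+\infty.$$
Hence there are $t_k\in[2^k,2^{k+1})$ with $\sum_k2^kp(t_k)<+\infty$. We take $A_0=\{g\le t_0\}$ and $A_k=\{t_{k-1}<g\le t_k\}$ for $k\ge1$. For $k\ge 1$, the sum of the two perimeters of $A_k$ is at most $p(t_{k-1})+p(t_k)$.
\end{proof}

The next lemma is a stationary form of Gustin's boxing inequality \cite{gus}. It applies to $S$ as well as to $T$.

\begin{lem}\label{boxing}
Let $A\subset X$ be Borel and $k\ge0$. There are a Borel set of centers $A'\subset A$, a Borel function $\rho:A'\to[1,2^k]$ and a Borel partition of $A$ into clusters $\Gamma_x$, $x\in A'$, such that $\Gamma_x\subset\{T^vx\mid\|v\|_\infty\le2\rho(x)\}$ and
$$\int_{A'}\rho^{d-1}\,d\mu\le C\left(\per_T(A)+2^{-k}\mu(A)\right).$$
\end{lem}

\begin{proof}
Write $Q(x,\rho)=\{T^vx\mid v\in Q(0,\rho)\}$ and
$$f=\sum_i|\indic_A\circ T^{e_i}-\indic_A|+2^{-k}\indic_A.$$
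For $x\in A$ let $\rho(x)$ be the least $\rho\in\{1,2,4,\dots,2^k\}$ such that $A$ fills at most one half of $Q(x,\rho)$, and let $\rho(x)=2^k$ if there is no such $\rho$. We have
\begin{equation}\label{cube}
\sum_{Q(x,\rho(x))}f\ge c\,\rho(x)^{d-1}.
\end{equation}
Indeed, in the first case $A$ fills at least a fraction $c$ of this cube, by minimality or because $x\in A$, and \eqref{cube} follows from \eqref{poincare}. In the second case it follows from the term $2^{-k}\indic_A$.

We go through the radii in decreasing order. For each of them we select a Borel maximal disjoint family among the cubes $Q(x,\rho(x))$ which have this radius and avoid the cubes already selected. For every $x\in A$, the cube $Q(x,\rho(x))$ meets a selected cube $Q(x',\rho(x'))$ with $\rho(x')\ge\rho(x)$. We choose one such $x'$ and put $x$ in $\Gamma_{x'}$. Let $A'$ be the set of centers of the nonempty clusters. Since the selected cubes are disjoint, \eqref{cube} and mass transport give $\int_{A'}\rho^{d-1}\le C\int f$.
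\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
We fix $k$ and first move the points of $A_k$. We identify the orbit of $x$ with $\Z^d$ through $v\mapsto T^vx$. Lemma~\ref{boxing}, applied to $T$ and to $S$, gives two partitions of $A_k$. For a $T$-cluster $\Gamma$, let $y_\Gamma\in\Z^d$ be its center and $\rho_\Gamma$ its radius. For an $S$-cluster $\Gamma'$, of radius $\rho_{\Gamma'}$, let $y_{\Gamma'}$ be the image of its center under $P$. A cluster of radius $\rho$ has at most $C\rho^d$ points. Since $F^{-1}$ is Lipschitz,
$$|v-y_\Gamma|\le C\rho_\Gamma\quad\text{for $v\in\Gamma$,}\qquad|P(v)-y_{\Gamma'}|\le C\rho_{\Gamma'}\quad\text{for $v\in\Gamma'$.}$$
We also choose a stationary maximal $2^k$-separated subset of $\Z^d$, whose points we call {\em hubs}. We denote by $h_\Gamma$ and $h_{\Gamma'}$ hubs nearest to $y_\Gamma$ and $y_{\Gamma'}$.

A point $v\in\Gamma\cap\Gamma'$ is sent to $P(v)$ along the polygonal line
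$$v\to y_\Gamma\to h_\Gamma\to h_{\Gamma'}\to y_{\Gamma'}\to P(v).$$
This line stays within distance $C2^k$ of $v$, because $|b|\le2^{k+1}$ on $A_k$. Let $V^k$ be the sum of all these lines, so that
\begin{equation}\label{divk}
\dv V^k=\sum_{v\in(A_k)_x}\left(\delta_v-\delta_{P(v)}\right).
\end{equation}
We split $V^k$ into {\em pieces} of three kinds:
$$\sum_{v\in\Gamma}\big([v,y_\Gamma]+[y_\Gamma,h_\Gamma]\big),\qquad m_{hh'}[h,h'],\qquad\sum_{v\in\Gamma'}\big([h_{\Gamma'},y_{\Gamma'}]+[y_{\Gamma'},P(v)]\big).$$
Here $m_{hh'}\ge1$ is the number of points whose line uses the ordered pair of hubs $(h,h')$. The {\em radius} of these pieces is, respectively, $\rho_\Gamma$, $m_{hh'}^{1/d}$ and $\rho_{\Gamma'}$. The {\em tube} $\tau$ of a piece $\sigma$ of radius $\rho$ is the $\rho$-neighborhood of its support.

In all three cases $1\le\rho\le C2^k$, the piece is a sum of at most $C\rho^d$ segments, and it lies within distance $C\rho$ of one segment of length at most $C2^k$. Therefore
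\begin{equation}\label{piece}
|\tau|\le C\rho^{d-1}2^k,\qquad|\sigma|(B(y,\rho))\le C\rho^{d+1}\quad\text{for all $y\in\R^d$.}
\end{equation}
If $z\in B_t$ is in the support of $\sigma$ and $\rho\le t$, then $B(z,\rho)\subset\tau\cap B_{2t}$. Integrating the second inequality of \eqref{piece} over $y\in\tau\cap B_{2t}$ we thus find
\begin{equation}\label{traffic}
|\sigma|(B_t)\le C\rho\,|\tau\cap B_{2t}|\qquad\text{if $\rho\le t$.}
\end{equation}

We now estimate the density of the tubes. A hub $h$ occurs in at most $C$ pairs $(h,h')$, and $m_{hh'}\le C\sum_{h_\Gamma=h}\rho_\Gamma^d$. Since $m\mapsto m^{(d-1)/d}$ is subadditive,
\begin{equation}\label{hubs}
\sum_{h'}m_{hh'}^{(d-1)/d}\le C\sum_{h_\Gamma=h}\rho_\Gamma^{d-1}.
\end{equation}
Let $N^k_x$ be the sum of the indicator functions of the tubes of $V^k_x$. By mass transport, \eqref{piece}, \eqref{hubs} and Lemma~\ref{boxing},
\begin{equation}\label{density}
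\int_X\int_IN^k_x(y)\,dy\,d\mu(x)\le Ca_k.
\end{equation}

It remains to sum over $k$. Let $0<\eta<2^{-d}$. By \eqref{density}, Lemma~\ref{levels} and the ergodic theorem, there exists $m$ such that for a.e.\ $x$ and all $t$ larger than some $t(x)$,
\begin{equation}\label{tail}
\int_{B_{2t}}\sum_{k>m}N^k_x\le\eta|B_{2t}|.
\end{equation}
Let $t>t(x)$. If a piece of some $V^k$ with $k>m$ meets $B_t$, then its radius satisfies $\rho\le t$. Otherwise $\tau\cap B_{2\rho}$ would contain a ball of radius $\rho$, contradicting \eqref{tail} with $\rho$ in place of $t$. Hence \eqref{traffic} applies to all these pieces, and
$$\sum_{k>m}|V^k|(B_t)\le Ct\int_{B_{2t}}\sum_{k>m}N^k\le C\eta\,t^{d+1}.$$
For $k\le m$ the radii are at most $C2^m$, so that \eqref{traffic} and the ergodic theorem give $\sum_{k\le m}|V^k|(B_t)=O(t^d)$. As $\eta$ is arbitrarily small, $\sum_k|V^k|(B_t)=o(t^{d+1})$ almost surely. In particular $V=\sum_kV^k$ is locally finite. Its divergence is obtained by summing \eqref{divk}, and is the required one because $P$ is a bijection from $\Z^d$ onto $\Lambda$.
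\end{proof}

The {\em $L^1$ full group} $[T]_1$ is the group of measure preserving bijections of $X$ of the form $x\mapsto T^{v(x)}x$ with $v\in L^1$.

\begin{cor}\label{full}
For free ergodic actions $T$ and $S$ of $\Z^d$, the following are equivalent.
\begin{itemize}
\item[i)] $T$ and $S$ are integrably orbit equivalent.
\item[ii)] $T$ and $S$ are boundedly orbit equivalent.
\item[iii)] The groups $[T]_1$ and $[S]_1$ are isomorphic.
\end{itemize}
In particular, integrable orbit equivalence is an equivalence relation among these actions.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, i) implies ii). A bounded orbit equivalence is uniformly bi-Lipschitz on the orbits and therefore conjugates $[T]_1$ to $[S]_1$, so ii) implies iii). Finally, by \cite{lm}, any isomorphism between the $L^1$ full groups of two ergodic actions is the conjugation by a measure preserving bijection $\theta$. Then $\theta T^{e_i}\theta^{-1}\in[S]_1$ and $\theta^{-1}S^{e_i}\theta\in[T]_1$, which is i).
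\end{proof}

\section{Two examples}\label{examples}

Both examples are orbit equivalences from an odometer to itself. Given integers $r_k\ge2$, $k\ge1$, let $L_0=1$ and $L_k=r_1\cdots r_k$. Let $X=\prod_k\{0,\dots,r_k-1\}^d$, with the uniform product measure. We think of $x\in X$ as the formal sum $\sum_kL_{k-1}x_k$, and $T$ acts by addition with carry in each coordinate. This action is free and ergodic. Outside a null set, two points are in the same orbit if and only if all but finitely many of their digits agree.

Any sequence of permutations $\pi_k$ of the digit sets thus defines an orbit equivalence $\theta(x)=(\pi_k(x_k))_k$. Letting $\xi_k=\pi_k-\mathrm{id}$ and $x'=T^vx$, we have
\begin{equation}\label{digits}
\alpha(v,x)=v+\sum_kL_{k-1}\left(\xi_k(x'_k)-\xi_k(x_k)\right).
\end{equation}
When $v=e_i$, the digit $x_k$ changes with probability $1/L_{k-1}$, independently of its value, and then becomes $x_k+e_i$ modulo $r_k$. In this section $C$ depends only on $d$.

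\begin{pro}
Let $\varphi:\R_+\to\R_+$ be nondecreasing, with $\varphi(t)=o(t)$. There is an orbit equivalence such that all the $\varphi(|\alpha(e_i,\cdot)|)$ and $\varphi(|\beta(e_i,\cdot)|)$ are integrable and which is not cohomologous to a bounded one.
\end{pro}

\begin{proof}
Take $r_k=2$, and choose an infinite set $\mathcal K$ of positive even integers such that $\sum_{k\in\mathcal K}2^{-k}\varphi(2^{k+2})<+\infty$. For $k\in\mathcal K$ let $\pi_k$ exchange the two values of the first coordinate, and for $k\notin\mathcal K$ let $\pi_k$ be the identity. Then $\theta$ is an involution, so $\beta=\alpha$, and $\alpha(e_i,\cdot)=e_i$ for $i\ge2$. If $k$ is the largest index in $\mathcal K$ of a digit changed by $T^{e_1}$, then $|\alpha(e_1,x)|\le2^{k+2}$ by \eqref{digits}. If there is no such index, then $\alpha(e_1,x)=e_1$. This proves the integrability statement.

If $\theta$ were cohomologous to a bounded orbit equivalence, Birkhoff's theorem would show that $\alpha(ne_1,\cdot)/n$ converges in measure to a $T^{e_1}$-invariant function. This function would depend only on the first coordinate of $x$, and would therefore be constant. But for $n=2^{k-1}$, on a set of measure $1/2$, the quotient is equal to $-e_1$ if $k\in\mathcal K$ and to $e_1$ if $k\notin\mathcal K$.
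\end{proof}

\begin{thm}\label{counter}
There is an orbit equivalence such that the $\alpha(e_i,\cdot)$ are integrable and which is not cohomologous to a bounded one.
\end{thm}

The permutations we use dilate a large square slightly, and fill the gaps by spreading out a much smaller one.

\begin{lem}\label{perm}
Let $a\ge2$ be an integer, let $n$ be a multiple of $a+1$ and let $\ell=a^2n$. There is a permutation $\pi$ of $\Z^2$, equal to the identity outside $[0,2\ell)\times[0,\ell)$, such that
\begin{equation}\label{dilate}
\pi(u)=\left(u_1+\lfloor u_1/a^2\rfloor,u_2\right)\quad\text{on $[0,\ell)^2$,}\qquad\sum_{\Z^2}D(\pi-\mathrm{id})\le C\ell^2/a.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{counter}]
For each $k\ge1$ let $a=2^k$ and $q=ka^2$. Choose $j$ such that $(1-q^{-d})^j<1/2$, and take $n=(a+1)q^{j+1}$, $\ell=a^2n$ and $r_k=4\ell$. We let $\pi_k$ act on the first two coordinates by the permutation of Lemma~\ref{perm}, translated by $(\ell,\ell)$, and trivially on the others. Then $\xi_k$ vanishes when one of the first two coordinates is $0$ or $r_k-1$, and it does not depend on the other coordinates. By \eqref{digits} and \eqref{dilate},
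$$\|\alpha(e_i,\cdot)-e_i\|_1\le C\sum_k2^{-k}<+\infty.$$

Assume that $\theta'(x)=T^{\gamma(x)}\theta(x)$ is a bounded orbit equivalence. Choose $K\ge1$ such that $\theta'$ is $K$-bi-Lipschitz on almost every orbit and $E=\{|\gamma|\le K\}$ has measure at least $31/32$. Fix $k$. The first two coordinates of $x_k$ belong to $[\ell,2\ell)^2$ with probability $1/16$, and the conditional probability of $E$ given this event is at least $1/2$. By Fubini's theorem we may thus find in some orbit a cube of side $\ell L_{k-1}$ on which this event holds, the digits of index larger than $k$ are constant, and $E$ has density at least $1/2$. On this cube $\theta$ is within distance $CL_{k-1}$ of an affine map $H$ with linear part $\mathrm{diag}(1+a^{-2},1,\dots,1)$.

Divide the cube into $q^d$ equal subcubes, divide these in the same way, and so on, $j$ times. If each of the cubes we divide had a subcube disjoint from $E$, the density of $E$ would be at most $(1-q^{-d})^j<1/2$. Hence there is a cube $Q$, of side $t\ge qL_{k-1}$, all of whose $q^d$ subcubes meet $E$. Since $\theta'$ is $K$-Lipschitz,
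$$|\theta'-H|\le CKt/q\quad\text{on $Q$.}$$
Since its inverse is $K$-Lipschitz as well, $\theta'(Q)$ contains every lattice point $H(y)$ for which $y$ lies in the convex hull of $Q$, at distance at least $CK^2t/q$ from its boundary. Counting these points, we get for $k$ large
$$t^d\ge\left(1+\frac1{a^2}\right)\left(1-\frac{CK^2}{ka^2}\right)t^d,$$
which is false as soon as $k$ is large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perm}]
The formula in \eqref{dilate} maps $\Omega_1=[0,\ell)^2$ onto the rectangle $[0,\ell+n)\times[0,\ell)$ with $n$ columns removed, namely those of abscissa $j(a^2+1)+a^2$, $0\le j<n$.

The rectangle $\Omega_2=[\ell,\ell+(a+1)n)\times[0,\ell)$ is an $n\times an$ array of blocks of width $a+1$ and height $a$. The rectangle $[\ell+n,\ell+(a+1)n)\times[0,\ell+an)$ is an $n\times an$ array of blocks of width $a$ and height $a+1$. Let $\sigma$ map the first array to the second block by block. In each block it translates the first $a$ columns onto the first $a$ rows, and maps the last column onto the last row. Then $|\sigma-\mathrm{id}|\le Can$. Across an edge of $\Omega_2$, the increment of $\sigma-\mathrm{id}$ is zero except for a proportion $C/a$ of the edges, where it is at most $Ca$.

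The part of $\sigma(\Omega_2)$ at height at least $\ell$ is a square of side $an$. It is made of whole blocks, so its preimage is a rectangle $\Omega_3\subset\Omega_2$ with sides at most $2an$. We map this square onto the missing columns by
$$\kappa(\ell+n+ja+i,\ \ell+m)=\left(j(a^2+1)+a^2,\ ma+i\right),$$
where $0\le i<a$, $0\le j<n$ and $0\le m<an$. We let $\pi=\sigma$ on $\Omega_2\setminus\Omega_3$, $\pi=\kappa\circ\sigma$ on $\Omega_3$, and $\pi=\mathrm{id}$ outside $\Omega_1\cup\Omega_2$. This is a permutation of $\Z^2$.

It remains to sum the increments of $\pi-\mathrm{id}$. The edges inside $\Omega_1$ contribute at most $\ell^2/a^2$, and those inside $\Omega_2\setminus\Omega_3$ at most $C\,\sharp\Omega_2\le C\ell^2/a$. Inside $\Omega_3$ the increments are at most $Ca$, except for a proportion $C/a$ of the edges, where they are at most $Ca^2$. This gives $Ca(an)^2=C\ell^2/a$. There are at most $Can$ edges leaving $\Omega_3$, each with increment at most $C\ell$. There are at most $C\ell$ other edges leaving $\Omega_1$ or $\Omega_2$, each with increment at most $Can$. Since $an=\ell/a$, the lemma is proved.
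\end{proof}

\begin{thebibliography}{99}

\bibitem{aus} T. Austin, Behaviour of entropy under bounded and integrable orbit equivalence, {\em Geom. Funct. Anal.} 26 (2016), 1483--1525.

\bibitem{bel} R. M. Belinskaya, Partitions of Lebesgue space in trajectories defined by ergodic automorphisms, {\em Funct. Anal. Appl.} 2 (1968), 190--199.

\bibitem{bd} D. Boivin, Y. Derriennic, The ergodic theorem for additive cocycles of $\Z^d$ or $\R^d$, {\em Ergodic Theory Dynam. Systems} 11 (1991), 19--39.

\bibitem{bdf} D. Breit, L. Diening, M. Fuchs, Solenoidal Lipschitz truncation and applications in fluid mechanics, {\em J. Differential Equations} 253 (2012), 1910--1942.

\bibitem{cjlt} A. Carderi, M. Joseph, F. Le Ma\^{\i}tre, R. Tessera, Belinskaya's theorem is optimal, {\em Fund. Math.} 263 (2023), 51--90.

\bibitem{djr} A. del Junco, D. J. Rudolph, Kakutani equivalence of ergodic $\Z^n$ actions, {\em Ergodic Theory Dynam. Systems} 4 (1984), 89--104.

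\bibitem{ff} A. Fieldsteel, N. A. Friedman, Restricted orbit changes of ergodic $\Z^d$-actions to achieve mixing and completely positive entropy, {\em Ergodic Theory Dynam. Systems} 6 (1986), 505--528.

\bibitem{gal} G. P. Galdi, {\em An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, 2nd ed., Springer, 2011.

\bibitem{gs} Y. Ge, E. Sandier, On lattices with finite Coulombian interaction energy in the plane, arXiv:1307.2621.

\bibitem{gus} W. Gustin, Boxing inequalities, {\em J. Math. Mech.} 9 (1960), 229--239.

\bibitem{kst} A. S. Kechris, S. Solecki, S. Todorcevic, Borel chromatic numbers, {\em Adv. Math.} 141 (1999), 1--44.

\bibitem{lm} F. Le Ma\^{\i}tre, On a measurable analogue of small topological full groups, {\em Adv. Math.} 332 (2018), 235--286.

\bibitem{mu} A. S. Marks, S. T. Unger, Borel circle squaring, {\em Ann. of Math.} 186 (2017), 581--605.

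\bibitem{mos} J. Moser, On the volume elements on a manifold, {\em Trans. Amer. Math. Soc.} 120 (1965), 286--294.

\end{thebibliography}

\end{document}
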